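\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{condition}{Condition}
\renewcommand{\u}[1]{\underline{#1}}
\renewcommand{\b}[1]{\mathbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\Mf}{\mathfrak{M}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\of}{\mathfrak{o}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Sharp Mean Square and Exceptional Set Bounds\\ for Pairs of Quadratic Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
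\maketitle

\begin{abstract}
For a nonsingular pair of integral quadratic forms in $k\ge5$ variables, we show that the error in the Hardy--Littlewood formula, for representations by vectors of size $B$, has mean square sum $O(B^{k+\ep}+B^{4(k-2)/3+\ep})$. We also show that $O(N^{3/2+\ep})$ pairs of integers of size at most $N$ are represented everywhere locally but not globally. Both results improve theorems of Heath-Brown and Pierce, and both exponents are best possible for every $k\ge5$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $Q_1$ and $Q_2$ be quadratic forms in $k$ variables with integral matrices, and write $\u Q=(Q_1,Q_2)$. A pair of integers $\u n$ can be a value of $\u Q$ on $\Z^k$ only if it is a value on $\R^k$ and on every $\Z_p^k$. We ask how often the converse fails, and how closely the number of representations follows the prediction of the circle method. The following hypothesis is in force throughout.

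\begin{condition}
The Jacobian matrix of $\u Q$ has rank $2$ at every non-zero $\b x\in\overline{\Q}^k$ with $\u Q(\b x)=\u0$.
\end{condition}

Given a smooth weight $w:\R^k\to[0,\infty)$ of compact support, set
\[R_B(\u n)=\sum_{\substack{\b x\in\Z^k\\ \u Q(\b x)=\u n}}w(\b x/B),\qquad
M_B(\u n)=\Sf(\u n)\Jc_w(B^{-2}\u n)B^{k-4},\]
where the singular series $\Sf$ and singular integral $\Jc_w$ are given by (\ref{SJ}). Both quantities vanish unless $|\u n|\ll B^2$. With $F(\u n)=\det(n_2Q_1-n_1Q_2)$ we define
\[\Vc(B)=\sum_{F(\u n)\ne0}|R_B(\u n)-M_B(\u n)|^2.\]
Finally, let $\mathcal E(N)$ be the number of $\u n$ with $|n_1|,|n_2|\le N$ that are represented over $\R$ and every $\Z_p$, but not over $\Z$.

For $k\ge5$, Heath-Brown and Pierce \cite{HBP} used a two-dimensional Kloosterman refinement to bound the part of $\Vc(B)$ with $|n_1|,|n_2|\le B^2$ by $O(B^{2k-4-1/16})$. They deduced that $\mathcal E(N)\ll N^{2-1/(8k^3)}$, and showed that $\mathcal E(N)$ can have order $N^2$ when $k=4$. Their approach has been carried over to three quadratic forms by Pierce, Schindler and Wood \cite{PSW}, and to a cubic and a quadratic form by Arala, Bernert and Glas \cite{ABG}. We know of no later improvement to the two bounds themselves.

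Our principal result is the following.

\begin{thm}\label{t1}
Let $k\ge5$. Then for any $\ep>0$ we have
\[\Vc(B)\ll_{Q_1,Q_2,w,\ep}B^{k+\ep}+B^{4(k-2)/3+\ep}.\]
\end{thm}

The first term represents square-root cancellation, and is the larger for $k\le8$. The second term is genuinely present, and neither exponent can be lowered for any pair of forms.

\begin{thm}\label{t2}
If $k\ge8$ and $w$ is not identically zero, then $\Vc(B)\gg B^{4(k-2)/3}$ for all large $B$. If $5\le k\le7$ and $\delta>0$, there is a weight $w$ for which the bound $\Vc(B)\ll B^{k-\delta}$ is false.
\end{thm}

The main term $M_B(\u n)$ can be small when $F(\u n)$ is small at some place, so Theorem \ref{t1} does not by itself give the correct order for the exceptional set. A further argument does.

\begin{thm}\label{t3}
Let $k\ge5$. Then for any $\ep>0$ we have
\[\mathcal E(N)\ll_{Q_1,Q_2,\ep}N^{3/2+\ep}.\]
For every $k\ge5$ there are forms satisfying Condition 1 for which $\mathcal E(N)\gg N^{3/2}$ when $N$ is large.
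\end{thm}

Our method also applies to individual $\u n$. An asymptotic formula for $R_B(\u0)$ was proved by Munshi \cite{Mun} for $k\ge11$, and by Li, Rydin Myerson and Vishe \cite{LRMV} for $k\ge10$, the latter saving any power of $B$ below $1/6$ for even $k$ and below $1/15$ for odd $k$. Kim and Yeon \cite{KY} have recently treated systems of $R$ forms in $4R+1$ variables, and hence pairs with $k\ge9$, with an unspecified power saving. We obtain the following error term, which is of square-root size for $k\le16$.

\begin{thm}\label{t4}
Let $k\ge9$. Then, uniformly for $\u n\in\Z^2$,
\[R_B(\u n)=M_B(\u n)+O_{Q_1,Q_2,w,\ep}\big(B^{k/2+\ep}+B^{(2k-8)/3+\ep}\big).\]
\end{thm}

\subsection{Method of proof}

We use the circle method, with generating function
\[S(\u\al)=\sum_{\b x\in\Z^k}w(\b x/B)e(\u\al\cdot\u Q(\b x)).\]
As is classical, the pencil determines an algebra $K=\Q[\theta]=\Q[t]/(\Phi)$ of degree $k$. We approximate $\al_1+\al_2\theta$ by an element $\gamma\in K$, rather than approximating $\u\al$ by a rational point. If $H(\u\al)$ measures the best such approximation, then $|S(\u\al)|^2\ll B^k/H(\u\al)$.

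Bounds for theta sums in terms of lattice heights are well known, and are the starting point of \cite{KY}. For two forms in $k\ge9$ variables, Kim and Yeon use homogeneous dynamics to bound the moments of order $s<4/k$ of a function comparable to $1/H$, over the whole unit square. We will show that on the minor arcs one can reach $s=8/k$, and will give a bound for every $s\le1$.

To do this we write $\gamma=f(\theta)/g(\theta)$, with integer polynomials $g,f$ of degrees $d$ and $d+1$. The case $d=0$ gives the major arcs, and $d=1$ gives the second term in Theorem \ref{t1}. For every $d$ we complete the row $(g,f)$ to a polynomial matrix of determinant $\Phi$. These matrices fall into a controlled number of classes, and those in one class repel each other. We can therefore surround them by disjoint convex bodies and compare volumes. The classes are described by Serre's construction of rank two bundles, and the idea of modifying a bundle along a curve is borrowed from the proof of Bogomolov's restriction theorem; see \cite[Chapters 5 and 7]{HL}. A different repulsion principle was introduced into the circle method by Rydin Myerson \cite{RM}.

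From \cite{HBP} we take estimates for the singular series and singular integral, and two elementary facts about the forms. These are stated where they are needed, with the numbering of the arXiv version.

\subsection{Notation}

Vectors of length $2$ are underlined and vectors of length $k$ are in bold type. A form and its matrix share the same symbol. Let $V_n$ be the space of real polynomials in $t$ of degree at most $n$, which we also regard as binary forms of degree $n$, and let $V_n(\Z)$ consist of those with integer coefficients. We identify $\u\al\in\R^2$ with $\al=\al_1+\al_2t\in V_1$. For a vector, a polynomial, or a matrix of polynomials, $|\cdot|$ is the largest modulus of a coefficient. Scalars are identified with scalar matrices.

Implied constants may depend on the forms, the weight, and the small positive parameters $\ep$ and $\eta$. The value of $\ep$ may change from line to line. We take $B$ large, and call a quantity negligible if it is $O(B^{-C})$ for every fixed $C$.

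\section{Heights and resultants}

\subsection{Normalizing the pencil}

By \cite[Proposition 2.1]{HBP}, Condition 1 holds if and only if $F$ is non-zero and has distinct linear factors. We may replace $\u Q$ by $\Xi\u Q$ for any nonsingular $2\times2$ integer matrix $\Xi$. Indeed, the singular series and singular integral are formed from local densities, so this moves the values of $R_B$ and $M_B$ from $\u n$ to $\Xi\u n$, and makes both vanish off $\Xi\Z^2$. Exceptional pairs are carried to exceptional pairs.

We may thus assume that $Q_1$ is nonsingular and that $T=Q_1^{-1}Q_2$ is an integer matrix. Then $\Phi(t)=\det(t-T)$ is monic and square-free, and $\u\al\cdot\u Q$ has matrix $Q_1\al(T)$.

\subsection{Heights}

The following definitions make sense for any monic square-free $\Phi\in\Z[t]$ of degree $k\ge1$. Let $K=\Q[t]/(\Phi)=\prod_jK_j$, where $K_j$ is a number field of degree $k_j$ with ring of integers $\of_j$. Let $\theta$ be the image of $t$ and let $\theta_1,\ldots,\theta_k$ be the roots of $\Phi$. We write $\Theta_j$ for the set of indices $i$ belonging to $K_j$, and $u\mapsto u^{(i)}$ for the corresponding embeddings.

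For $u,l\in K_j$ and $i\in\Theta_j$ put
\[\|(u,l)\|_i=B^{-1}|u^{(i)}|+B|l^{(i)}-\al(\theta_i)u^{(i)}|,\]
and let $\Nm(u,l)$ be the norm of the fractional ideal generated by $u$ and $l$. For $\gamma=l/u\in K_j$ we define
\[H_j(\gamma,\al)=\Nm(u,l)^{-1}\prod_{i\in\Theta_j}\|(u,l)\|_i .\]
This depends only on $\gamma$, and is at least $B^{-k_j}$. We then set
\[H_j(\al)=\min_{\gamma\in K_j}H_j(\gamma,\al),\qquad H(\al)=\prod_jH_j(\al).\]
These functions are periodic modulo $\Z^2$, and Minkowski's theorem gives $H_j(\al)\ll1$. On considering the norm of $ul'-u'l$ we see that
\begin{equation}\label{sep}
\prod_{i\in\Theta_j}\|(u,l)\|_i\|(u',l')\|_i\ge\Nm(u,l)\Nm(u',l')\qquad\mbox{if }ul'\ne u'l.
\end{equation}
In particular $H_j(\gamma,\al)H_j(\gamma',\al)\ge1$ whenever $\gamma\ne\gamma'$.

\begin{lemma}\label{theta}
Uniformly for $\b z\in\R^k$ we have
\[\Big|\sum_{\b x\in\Z^k}w(\b x/B)e(\u\al\cdot\u Q(\b x)+\b z\cdot\b x)\Big|^2\ll B^kH(\al)^{-1}.\]
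\end{lemma}

By Weyl differencing and Poisson summation the left-hand side is
\[\ll_C B^k\sum_{\b u,\b l\in\Z^k}\big(1+B^{-1}|\b u|+B|\b l-2Q_1\al(T)\b u|\big)^{-C}.\]
Since $\Phi$ is square-free we can identify $\Q^k$ with $K$ so that $T$ acts as $\theta$. After rescaling, both $\Z^k$ and $(2Q_1)^{-1}\Z^k$ lie in $\prod_j\of_j$. It therefore suffices to show, for $R\ge1$, that there are $O(R^{2k_j}/H_j(\al))$ pairs $(u,l)\in\of_j^2$ with $\max_i\|(u,l)\|_i\le R$.

A covering argument reduces this to showing that there are $O(1/H_j(\al))$ pairs with $\max_i\|(u,l)\|_i\le1/2$. By (\ref{sep}) all such pairs lie on one line $l=\gamma u$. Then $u$ belongs to the denominator ideal $\mathfrak q$ of $\gamma$, and $|u^{(i)}|\le\|(1,\gamma)\|_i^{-1}$. An ideal $\mathfrak q$ contains $O(1+\prod r_i/\Nm\mathfrak q)$ elements with $|u^{(i)}|\le r_i$, and $H_j(\gamma,\al)=\Nm\mathfrak q\prod_i\|(1,\gamma)\|_i$. The lemma follows.

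\subsection{Resultants}

For $\tau=(g,f)\in V_d\times V_{d+1}$ let $\Res\tau$ be the resultant of $g$ and $f$ as binary forms. It is homogeneous of degree $2d+1$, and equals $g$ when $d=0$.

\begin{lemma}\label{res}
(i) Let $\Res\tau\ne0$ and $n\ge2d$. The map $x\mapsto p=gx_1+fx_2$ from $V_{n-d}\times V_{n-d-1}$ to $V_n$ is onto, its kernel consists of the pairs $\phi\cdot(-f,g)$ with $\phi\in V_{n-2d-1}$, and the Lebesgue measures satisfy $d\phi\,dp=|\Res\tau|\,dx$.

(ii) If $k\ge2d+1$ then $\Res\tau\ll|\tau|^{2d+1-k}\prod_{i\le k}|\tau(\theta_i)|$.

(iii) For $0<\ep<1$ we have $\int_{|\tau|\le Y}|\Res\tau|^{\ep-1}d\tau\ll Y^{2+(2d+1)\ep}$.
\end{lemma}

Part (i) is Cayley's formula for the resultant as the determinant of the Koszul complex \cite[Chapter 3 and Appendix A]{GKZ}.

For (ii) we may take $|\tau|=1$. We follow the map in (i), for $n=2d$, by evaluation at the $2d+1$ roots where $|\tau(\theta_i)|$ is least. Hadamard's inequality then bounds $\Res\tau$ by the product of these values. Any remaining value is $\gg1$, since $\tau$ cannot be small at $d+2$ of the roots.

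For (iii) we may take $Y=1$. After applying one of finitely many rotations to the binary forms, we may suppose that $g$ has leading coefficient $g_d\gg|g|$, so that its roots $\rho_1,\ldots,\rho_d$ are bounded. We use as coordinates $g_d$, the $\rho_i$, the values $f(\rho_i)$, and the top two coefficients of $f$. The two Vandermonde determinants in the Jacobian cancel, leaving a factor of order $|g_d|^d$. Since $|\Res\tau|=|g_d|^{d+1}\prod_i|f(\rho_i)|$, the integral converges.

\section{Approximation by rational functions}

\subsection{Results}

In this section $\Phi$ is any monic square-free integer polynomial of degree $k$, and $0\le d\le(k-1)/2$. We call $\sigma=(g,f)\in V_d(\Z)\times V_{d+1}(\Z)$ \emph{admissible} if its coefficients have no common factor, $\Res\sigma\ne0$, and $g$ is coprime to $\Phi$. We then put $\gamma_\sigma=f(\theta)/g(\theta)$, and use the same symbol for its component in each $K_j$. Let
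\[D_\al=\begin{pmatrix}B^{-1}&-B\al\\0&B\end{pmatrix},\qquad \sigma D_\al=\big(g/B,\,B(f-\al g)\big),\qquad\|\sigma\|=|\sigma D_\al|.\]
Note that
\begin{equation}\label{resD}
|\Res(\sigma D_\al)|=B^{-1}|\Res\sigma|\ge B^{-1}.
\end{equation}

The following estimate is the key to all our results.

\begin{prop}\label{key}
Let $B^{-1}\le Y\ll B$ and $0<h_j\ll1$, and put $h=\prod_jh_j$. The set of $\u\al\in[0,1]^2$ for which some admissible $\sigma$ satisfies
\begin{equation}\label{dyadic}
Y\le\|\sigma\|<2Y,\qquad h_j\le H_j(\gamma_\sigma,\al)<2h_j\quad\mbox{for all }j,
\end{equation}
has measure $O(B^{-1+\ep}hY^{2d+3-k})$.
\end{prop}

Set $d^*=k-1-d\ge d$. Let $\mathcal M$ be the real vector space of $2\times2$ matrices with first row in $V_d\times V_{d+1}$ and second row in $V_{d^*}\times V_{d^*+1}$. We write $\Nm(\sigma)$ for the product over $j$ of the norms $\Nm(g(\theta),f(\theta))$.

\begin{lemma}\label{classes}
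To each admissible $\sigma$ we can attach a positive integer
\[X(\sigma)\asymp|\Res\sigma|/\Nm(\sigma)\]
and a matrix $A_\sigma\in\mathcal M$ with rational coefficients, first row $\sigma$ and determinant $\Phi$, with the following property. The $\sigma$ with $X(\sigma)\le X$ fall into $O(X^{3+\ep})$ classes, and $\adj(A_{\sigma_1})A_{\sigma_2}$ has integer coefficients whenever $\sigma_1$ and $\sigma_2$ lie in the same class.
\end{lemma}

From (\ref{resD}) and the definition of $H_j$ we have
\begin{equation}\label{nu}
\frac{|\Res(\sigma D_\al)|}{\prod_i|(\sigma D_\al)(\theta_i)|}\asymp\frac{X(\sigma)}{B\prod_jH_j(\gamma_\sigma,\al)}.
\end{equation}
Lemma \ref{res}(ii) therefore yields
\begin{equation}\label{Xbd}
1\le X(\sigma)\ll B\|\sigma\|^{2d+1-k}\prod_jH_j(\gamma_\sigma,\al).
\end{equation}

\subsection{Proof of Lemma \ref{classes}}

We work on the regular surface $\mathbb P^1_\Z$, where $V_n(\Z)=H^0(\Oc(n))$. The common zeros of $g$ and $f$ form a finite scheme, whose coordinate ring has order $|\Res\sigma|$. Let $W$ be the finite subscheme defined by the ideal quotient $\mathcal I_W=((g,f):\Phi)$, and let $X(\sigma)=\#\Oc_W$. Multiplication by $\Phi$ embeds $\Oc_W$ in $\Oc/(g,f)$, with cokernel $\Z[\theta]/(g(\theta),f(\theta))$. This cokernel has order $\asymp\Nm(\sigma)$, since $\Z[\theta]$ has finite index in $\prod_j\of_j$. Thus $X(\sigma)$ has the stated size.

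Let $\mathcal F_\sigma\subset\Oc\oplus\Oc(1)$ be the sheaf of rows $(x,y)$ such that $\Phi$ divides $gy-fx$, and put $\pi(x,y)=(gy-fx)/\Phi$. Since $g$ and $f$ have no common divisor we obtain an exact sequence
\[0\longrightarrow\Oc(-d)\stackrel{\sigma}{\longrightarrow}\mathcal F_\sigma\stackrel{\pi}{\longrightarrow}\mathcal I_W(-d^*)\longrightarrow0.\]
We place two pairs in the same class if they give the same $W$ and the same element of $\mathrm{Ext}^1(\mathcal I_W(-d^*),\Oc(-d))$.

As $H^1(\Oc(d^*-d))=0$, the local-to-global sequence embeds this group in the global sections of
\[\mathcal{E}xt^1(\mathcal I_W(-d^*),\Oc(-d))\cong\mathcal{E}xt^2(\Oc_W,\Oc).\]
By duality over two-dimensional regular local rings, the last sheaf has the same length as $\Oc_W$ at each point. Hence each $W$ gives at most $\#\Oc_W$ classes.

It remains to count the schemes $W$, for which we recall an estimate of Segal \cite{Seg}. An ideal of finite index in $\Z[t]$ has a $\Z$-basis $b_0,b_1,\ldots$, with $b_i$ of degree $i$ and leading coefficient $a_i>0$. The ratios $c_i=a_{i-1}/a_i$ are integers, and the index is $\prod_{i\ge1}c_i^i$. Moreover $c_ib_i-tb_{i-1}$ is an integral combination of $b_0,\ldots,b_{i-1}$, whose coefficients matter only modulo $c_i$. Thus at most $\prod c_i^i$ ideals have given $c_i$, and the Dirichlet series counting ideals by index is majorized by $\prod_{i\ge1}\zeta(i(s-1))$. This converges for $s>2$. Each $W$ is a disjoint union of a subscheme of one affine chart and a subscheme of the other. So there are $O(X^{2+\ep})$ schemes $W$ with $\#\Oc_W\le X$, and $O(X^{3+\ep})$ classes.

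In each class choose one member $\sigma_0$. By Lemma \ref{res}(i) we can complete it to a rational matrix $A_{\sigma_0}\in\mathcal M$ of determinant $\Phi$. The second row is a section of $\mathcal F_{\sigma_0}(d^*)\otimes\Q$ with image $1$ under $\pi$. For any other member $\sigma$, fix an isomorphism of extensions $\mathcal F_{\sigma_0}\to\mathcal F_\sigma$, and let the rows of $A_\sigma$ be the images of the rows of $A_{\sigma_0}$. Then $A_\sigma$ has first row $\sigma$ and determinant $\Phi$.

The resulting isomorphism $\mathcal F_{\sigma_1}\to\mathcal F_{\sigma_2}$ is right multiplication by $A_{\sigma_1}^{-1}A_{\sigma_2}$. We apply it to $(\Phi,0)$ and $(0,\Phi)$, which are sections of $\mathcal F_{\sigma_1}$ over $\Z[t]$. This shows that $\adj(A_{\sigma_1})A_{\sigma_2}$ has entries in $\Z[t]$, and completes the proof.

\subsection{The convex bodies}

For $\phi\in V_{d^*-d}(\Z)$ put $U_\phi=\left(\begin{smallmatrix}1&0\\ \phi&1\end{smallmatrix}\right)$. The integrality in Lemma \ref{classes} persists if each $A_\sigma$ is multiplied on the left by any $U_\phi$. Indeed this changes the product by a multiple of $(-f_1,g_1)^T(g_2,f_2)$ with a factor from $\Z[t]$.

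Write $\lambda_i=h_j^{1/k_j}$ for $i\in\Theta_j$, so that $\lambda_i\ll1$ and $\prod_i\lambda_i=h$. Let $c>0$ be a small constant. Suppose that $\sigma$ and $\al$ satisfy (\ref{dyadic}), and let $A=U_\phi A_\sigma D_\al$. We define $\Omega(A)$ to be the set of $G\in\mathcal M$ for which the matrix $E=\adj(A)G-\Phi$ satisfies
\[|E|\le c,\qquad|E(\theta_i)|\le c\lambda_i^2\quad(1\le i\le k).\]
This is a convex body, symmetric about $A$, and $\Omega(U_\phi A)=U_\phi\Omega(A)$.

Let $G\in\Omega(A)$ have first row $\tau$ and determinant $\Psi$. Then $\Phi G=A(\Phi+E)$ and $\Phi\Psi=\Phi^2+\Phi\,\mathrm{tr}\,E+\det E$. For polynomials of bounded degree one has $|p_1p_2|\asymp|p_1||p_2|$. Using this, and differentiating the second identity at $\theta_i$, we find that
\begin{equation}\label{amb}
|\tau|\ll Y,\qquad|\Psi-\Phi|\ll c,\qquad\Psi(\theta_i)\ll c\lambda_i^2 .
\end{equation}
Here and in the proof of Lemma \ref{disj} the implied constants are independent of $c$.

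\begin{lemma}\label{volume}
We have $\vol\Omega(A)\gg_c X(\sigma)^2h^2B^{-2}$.
\end{lemma}

The body is a product of two sets, one for each column. Write $(\tilde g,\tilde f)=\sigma D_\al$, and let $r=0$ for the first column and $r=1$ for the second. The map $y\mapsto x=\adj(A)y$ sends $V_{d+r}\times V_{d^*+r}$ injectively into
\[\mathcal L=\{x\in V_{k+r}\times V_{k+r-1}:\ \Phi\mid\tilde gx_1+\tilde fx_2\},\]
since $\tilde gx_1+\tilde fx_2=\Phi y_1$. Both spaces have dimension $k+2r+1$, so the map is a bijection.

For $x\in\mathcal L$ the vector $x(\theta_i)$ lies on a fixed line, which is real if $\theta_i$ is real. Hence the conditions $|x|\le c$ and $|x(\theta_i)|\le c\lambda_i^2$ define a subset of $\mathcal L$ with Euclidean measure $\gg_c\prod_i\lambda_i^2=h^2$.

To find the Jacobian we apply Lemma \ref{res}(i) with $n=k+d+r$. The coordinate $\phi$ on the kernel is $y_2$, up to translation. We decompose $dp$ as $dy_1\,d\bar p$, where $\bar p$ is the residue of $p$ modulo $\Phi$, and $dx$ as $dx_{\mathcal L}\,dx_\perp$, along and orthogonal to $\mathcal L$. The map $x\mapsto(x(\theta_i))_{i\le k}$ is a fixed surjection onto $(K\otimes\R)^2$, and $\bar p(\theta_i)=(\sigma D_\al)(\theta_i)\cdot x(\theta_i)$. Thus $d\bar p\asymp\prod_i|(\sigma D_\al)(\theta_i)|\,dx_\perp$, and (\ref{nu}) gives
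\[dy\asymp\frac{X(\sigma)}{Bh}\,dx_{\mathcal L}.\]
Each column therefore contributes a factor $\gg_cX(\sigma)h/B$, as required.

\begin{lemma}\label{disj}
Let $c$ be small enough. For $r=1,2$ let $\sigma_r,\al_r$ satisfy (\ref{dyadic}), with $\sigma_1$ and $\sigma_2$ in the same class, and put $A_r=U_{\phi_r}A_{\sigma_r}D_{\al_r}$. If $\Omega(A_1)$ meets $\Omega(A_2)$, then there is an $a\in V_1(\Z)$ such that
\[|\al_1-\al_2+a|<B^{-2},\qquad U_{\phi_2}A_{\sigma_2}=U_{\phi_1}A_{\sigma_1}\begin{pmatrix}1&a\\0&1\end{pmatrix}.\]
\end{lemma}

Let $G$ lie in both bodies, with associated matrices $E_1,E_2$, and put $\Pi=\adj(A_1)A_2$. Multiplying $\adj(A_1)G$ by $\adj(G)A_2$ gives
\[\Psi\Pi=(\Phi+E_1)\adj(\Phi+E_2).\]
By (\ref{amb}) this implies $|\Pi-\Phi|\ll c$. We now differentiate at $\theta_i$. The derivative of the right-hand side is $O(c\lambda_i^2)$, as is $\Psi(\theta_i)$, while $|\Psi'(\theta_i)|\gg1$. Hence
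\begin{equation}\label{Pi}
\Pi(\theta_i)\ll c\lambda_i^2.
\end{equation}

On the other hand $\Pi=D_{\al_1}^{-1}\Pi_0D_{\al_2}$, where $\Pi_0=\adj(U_{\phi_1}A_{\sigma_1})U_{\phi_2}A_{\sigma_2}$ has integer coefficients. Write $\gamma_r=\gamma_{\sigma_r}$. The rows of $A_{\sigma_r}(\theta)$ are multiples of $(1,\gamma_r)$, so that
\[\Pi_0(\theta)=z\begin{pmatrix}-\gamma_1\\1\end{pmatrix}(1,\gamma_2)\]
for some $z\in K$. Since the entries are integral, the component $z_j$ lies in the product of the denominator ideals of $\gamma_1$ and $\gamma_2$ in $K_j$. If $z_j\ne0$ it follows that
\[\prod_{i\in\Theta_j}|\Pi(\theta_i)|\gg H_j(\gamma_1,\al_1)H_j(\gamma_2,\al_2)\ge h_j^2,\]
which contradicts (\ref{Pi}) for small $c$.

Thus $z=0$, and $\Pi_0=\Phi\Pi_1$ for an integral matrix $\Pi_1$ of determinant $1$. The diagonal entries of $\Pi_0$ have degree at most $k$, the lower left entry has degree at most $k-1$, and the upper right entry has degree at most $k+1$. Hence $\Pi_1=\pm\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ with $a\in V_1(\Z)$. Finally $D_{\al_1}^{-1}\Pi_1D_{\al_2}=1+O(c)$. This shows that the sign is positive and that $B^2|\al_1-\al_2+a|\ll c$, proving the lemma.

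\subsection{Proof of Proposition \ref{key}}

Fix $c$ as in Lemma \ref{disj}, and consider one class of pairs with $X/2<X(\sigma)\le X$. Among the points $\u\al$ arising from this class, choose a maximal set whose mutual distances modulo $\Z^2$ are at least $B^{-2}$. If it has $\mathcal N$ elements, the class contributes $O(\mathcal NB^{-4})$ to our measure.

For each chosen point take one $\sigma$ satisfying (\ref{dyadic}). By Lemma \ref{disj} the $\mathcal N$ bodies $\Omega(A_\sigma D_\al)$ and all their translates by the $U_\phi$ are pairwise disjoint. The bodies therefore embed disjointly in the quotient of the region (\ref{amb}) by the group of matrices $U_\phi$.

We integrate $|\Res\tau|^\ep$ over this quotient, where $\tau$ is the first row. The polynomials $\Psi$ allowed by (\ref{amb}) have measure $O(h^2)$. For fixed $\tau$, Lemma \ref{res}(i) with $n=k$ shows that the second rows have measure $O(h^2/|\Res\tau|)$ modulo the $U_\phi$. By Lemma \ref{res}(iii) the integral is $O(B^\ep h^2Y^2)$.

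On each body, $\Res\tau$ is a polynomial of bounded degree whose modulus at the centre is at least $B^{-1}$, by (\ref{resD}). An affine map makes the body comparable to a ball, so by compactness the mean of $|\Res\tau|^\ep$ over it is $\gg B^{-\ep}$. Lemma \ref{volume} now yields
\[\mathcal NX^2h^2B^{-2}\ll B^\ep h^2Y^2.\]

Each class thus contributes $O(B^{-2+\ep}Y^2X^{-2})$, and there are $O(X^{3+\ep})$ classes. By (\ref{Xbd}) we need only consider $X\ll BhY^{2d+1-k}$. Summing over dyadic values of $X$ completes the proof.

\section{Exponential sums: the minor arcs}

We return to the polynomial $\Phi$ attached to our forms, with $k\ge5$. For $L\ge1$ let $\Mf(L)$ be the set of $\u\al\in\R^2/\Z^2$ such that
\[|q\u\al-\u a|\le LB^{-2}\]
for some $q\le L$ and $\u a\in\Z^2$ with $(a_1,a_2,q)=1$. Its measure is $O(L^3B^{-4})$. Let $\mf(L)$ be its complement.

\begin{prop}\label{minor}
If $0<s\le1$ and $L\ge B^{1-1/k}$, then
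\[\int_{\mf(L)}H(\al)^{-s}\,d\u\al\ll B^\ep\big(1+B^{(sk-8)/3}\big).\]
\end{prop}

Given $\al$, choose $\gamma_j\in K_j$ with $H_j(\gamma_j,\al)=H_j(\al)\ll1$. Applying Minkowski's theorem to the denominator ideal, we can write $\gamma_j=l_j/u_j$ with $u_j,l_j\in\of_j$ and $\|(u_j,l_j)\|_i\ll1$.

Put $d_0=[(k-1)/2]$ and $\kappa=2d_0+3-k\in\{1,2\}$. For $Y_0\ge1$ consider the real pairs $\sigma_0=(g_0,f_0)\in V_{d_0}\times V_{d_0+1}$ satisfying
\[\|\sigma_0\|\le Y_0,\qquad|u_j^{(i)}f_0(\theta_i)-l_j^{(i)}g_0(\theta_i)|<1\quad(i\in\Theta_j,\mbox{ all }j).\]
In the coordinates $\sigma_0D_\al$ these $k$ linear forms have bounded coefficients. The pairs therefore form a symmetric convex body of volume $\gg B^{-1}Y_0^\kappa$. Hence there is a non-zero integral $\sigma_0$ with $\|\sigma_0\|^\kappa\ll B$, and it satisfies $g_0(\theta)\gamma_j=f_0(\theta)$ in every $K_j$. We have $g_0\ne0$, since $d_0+1<k$.

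On removing the highest common factor of $g_0$ and $f_0$ as integral binary forms, we obtain a pair $\sigma=(g,f)$ of degrees $d$ and $d+1$, say. It has $\Res\sigma\ne0$, and $B^{-1}\le\|\sigma\|\ll B^{1/\kappa}$. Let $\Sigma$ be the set of $j$ for which $g(\theta)\gamma_j=f(\theta)$, and put $k'=\sum_{j\in\Sigma}k_j$. The factor we removed vanishes in every other $K_j$, whence
\begin{equation}\label{kprime}
k'\ge k-(d_0-d)\ge2d+1.
\end{equation}
Since $g$ and $f$ have no common root, $g(\theta)\ne0$ in $K_j$ for $j\in\Sigma$. Thus $\sigma$ is admissible for the factor of $\Phi$ corresponding to $\Sigma$.

We now fix $d$, $\Sigma$, the dyadic size $Y$ of $\|\sigma\|$, and the dyadic sizes $h_j$ of $H_j(\al)$ for $j\in\Sigma$. There are $O(B^\ep)$ possibilities. The product $h=\prod_{j\in\Sigma}h_j$ satisfies $h\ll\min(1,Y^{k'})$. For $j\notin\Sigma$ the inequality (\ref{sep}) gives $H_j(\al)\gg Y^{-k_j}$. By Proposition \ref{key} the contribution to our integral is therefore
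\begin{equation}\label{contr}
\ll B^{-1+\ep}h^{1-s}Y^{2d+3-k'+s(k-k')}.
\end{equation}

Suppose first that $Y\gg1$, as must happen if $k'<k$. By (\ref{kprime}) the exponent of $Y$ is at most $2d+3+k-2k'\le\kappa$, so that (\ref{contr}) is $O(B^\ep)$.

It remains to consider $Y\le1$ and $k'=k$, when (\ref{contr}) is $O(B^{-1+\ep}Y^{2d+3-sk})$. If $d=0$ then $\sigma=\pm(q,a)$, and since $\u\al\in\mf(L)$ we have $Y\gg L/B\ge B^{-1/k}$. The contribution is again $O(B^\ep)$. If $d\ge1$ then (\ref{resD}) gives $Y^{2d+1}\gg B^{-1}$, whence $Y\gg B^{-1/3}$. The contribution is then
\[\ll B^{-1+\ep}Y^{5-sk}\ll B^\ep\big(1+B^{(sk-8)/3}\big).\]
This proves the proposition.

We also record a bound on the major arcs. Suppose that $(a_1,a_2,q)=1$ and that $U=\max(q,B^2|q\u\al-\u a|)$ is at most $B^{1-1/k}$. The pair $\sigma=(q,a)$ has $\|\sigma\|=U/B$, so $H_j(\gamma_\sigma,\al)<1$ for every $j$. By (\ref{sep}) it follows that $H_j(\al)=H_j(\gamma_\sigma,\al)$, and (\ref{Xbd}) yields
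\begin{equation}\label{Hmaj}
H(\al)\gg U^{k-1}B^{-k}.
\end{equation}

\section{Proof of Theorems \ref{t1} and \ref{t4}}

\subsection{The singular series and singular integral}

Put
\[S_q(\u a)=\sum_{\b x\bmod q}e\Big(\frac{\u a\cdot\u Q(\b x)}q\Big),\qquad
C(q;\u n)=q^{-k}\sum_{\substack{\u a\bmod q\\(a_1,a_2,q)=1}}S_q(\u a)e\Big(-\frac{\u a\cdot\u n}q\Big),\]
and $I(\u\beta)=\int w(\b x)e(\u\beta\cdot\u Q(\b x))d\b x$. Then
\begin{equation}\label{SJ}
\Sf(\u n)=\sum_{q=1}^\infty C(q;\u n),\qquad\Jc_w(\u\mu)=\int_{\R^2}I(\u\beta)e(-\u\beta\cdot\u\mu)\,d\u\beta.
\end{equation}
Let $\Jc_w(\u\mu;R)$ be the same integral restricted to $|\u\beta|\le R$. For $k\ge5$, Propositions 3.1 and 3.2 of \cite{HBP} show that $\Jc_w(\u\mu)$ is the weighted density of real solutions, that it is bounded, and that
\begin{equation}\label{Jtail}
\Jc_w(\u\mu)-\Jc_w(\u\mu;R)\ll R^{2-k/2+\ep}\qquad(R\ge1).
\end{equation}

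The function $C(q;\u n)$ is multiplicative in $q$. By \cite[Lemma 2.2 and Proposition 4.2]{HBP} we have, uniformly in $\u n$,
\begin{equation}\label{C1}
C(p;\u n)\ll p^{(3-k)/2},\qquad C(p^r;\u n)\ll p^{r(2-k/2)},
\end{equation}
and there is a constant $p_0$ such that
\begin{equation}\label{C2}
C(p;\u n)\ll p^{1-k/2},\qquad C(p^r;\u n)=0\quad(r\ge2)
\end{equation}
whenever $p>p_0$ and $p\nmid F(\u n)$. Taking Euler products, we deduce that
\begin{equation}\label{Csum}
\sum_q|C(q;\u n)|q^{k/2-2-\ep}\ll|\u n|^\ep\qquad(F(\u n)\ne0),
\end{equation}
and that $\sum_q|C(q;\u n)|q^{(k-5)/2-\ep}\ll1$ for all $\u n$.

For $1\le L\le B^2$ define the periodic function
\[S^*_L(\u\al)=B^k\sum_{q\le L}\ \sum_{\substack{(a_1,a_2,q)=1\\|q\u\al-\u a|\le LB^{-2}}}q^{-k}S_q(\u a)I\big(B^2(\u\al-\u a/q)\big).\]
It is supported on $\Mf(L)$, and has Fourier coefficients
\[M_{B,L}(\u n)=B^{k-4}\sum_{q\le L}C(q;\u n)\Jc_w(B^{-2}\u n;L/q).\]
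For $|\u n|\ll B^2$ with $F(\u n)\ne0$, the bounds (\ref{Jtail}) and (\ref{Csum}) give
\begin{equation}\label{MML}
M_B(\u n)-M_{B,L}(\u n)\ll B^{k-4+\ep}L^{2-k/2}.
\end{equation}
If $k\ge6$ we obtain the bound $O(B^{k-4+\ep}L^{(5-k)/2})$ in the same way, for all $\u n$.

\subsection{The mean square argument}

Take $L=B^{1-\eta}$ with $0<\eta\le1/k$. The individual arcs in $\Mf(L)$ are then disjoint. For $\u\al=\u a/q+\u\beta$ in one of them we have $q(B^{-1}+B|\u\beta|)\ll B^{-\eta}$. When we apply Poisson summation in residue classes modulo $q$, repeated integration by parts shows that the non-zero frequencies are negligible. Thus $S-S_L^*$ is negligible on $\Mf(L)$.

By Parseval's identity, Lemma \ref{theta}, and Proposition \ref{minor} with $s=1$,
\[\sum_{\u n}|R_B(\u n)-M_{B,L}(\u n)|^2\ll1+\int_{\mf(L)}|S(\u\al)|^2d\u\al\ll B^{k+\ep}+B^{4(k-2)/3+\ep}.\]
By (\ref{MML}), replacing $M_{B,L}$ by $M_B$ for the $O(B^4)$ relevant pairs $\u n$ costs $O(B^{k+(k-4)\eta+\ep})$. Since $\eta$ is arbitrarily small, Theorem \ref{t1} follows.

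Similarly, the case $s=1/2$ gives
\[R_B(\u n)-M_{B,L}(\u n)\ll1+\int_{\mf(L)}|S(\u\al)|\,d\u\al\ll B^{k/2+\ep}+B^{(2k-8)/3+\ep}.\]
For $\eta=1/k$ we have $M_B(\u n)-M_{B,L}(\u n)\ll B^{k/2}$ for all $\u n$. This proves Theorem \ref{t4}.

\section{Proof of Theorem \ref{t2}}

We now display the weight, writing $S_w$ and $\Vc_w$, and we allow it to take complex values. Any such weight is a linear combination of non-negative ones, and $\Vc_w(B)^{1/2}$ is a seminorm in $w$.

Let $\chi\ge0$ be smooth, with compact support in $\{\u\mu\in\R^2:F(\u\mu)\ne0\}$, and put $w_1(\b x)=w(\b x)\chi(\u Q(\b x))$. Then $\chi(B^{-2}\u n)R_B(\u n)$ is the representation function for the weight $w_1$. Take $L=B^{11/10}$ and $\mathfrak n=\mf(B^{6/5})$, so that $\mathfrak n$ has measure $1-o(1)$.

The Fourier series with coefficients $\chi(B^{-2}\u n)M_{B,L}(\u n)$ is the convolution of $S_L^*$ with a kernel that is negligible at distances beyond $B^{-2+1/20}$. It is therefore negligible on $\mathfrak n$. Parseval's identity and (\ref{MML}) now give
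\begin{equation}\label{low}
\int_{\mathfrak n}|S_{w_1}(\u\al)|^2d\u\al\ll_{w,\chi}\Vc_w(B)+B^{k-1/11}.
\end{equation}

\subsection{The case $k\ge8$}

Choose $\chi$ so that the non-negative function $w_1$ is not identically zero. Let $P=C_0B^{2/3}$, with $C_0$ a large constant. We consider the $\gg P^2$ polynomials $g=bt-b'$ with
\[P\le b'\le2P,\qquad cP\le b\le2cP,\qquad(b,b')=1,\qquad2\mid b,\]
where $c$ is small in terms of $T$. Then $\Delta=|\det g(T)|$ is odd, $\Delta\ll P^k$, and $g(T)^{-1}\ll P^{-1}$. Choose $f\in V_2(\Z)$ with $b^2f(b'/b)=1$, so that $f=g\al_g+b^{-2}$ for some $\al_g\in V_1$. Let $\mathcal B_g$ be the square $|\al-\al_g|\le c'B^{-2}$, with $c'$ small.

On $\mathcal B_g$ we have $|f-g\al|\ll B^{-4/3}$. If the squares for $g_1$ and $g_2$ meet modulo $\Z^2$, we may adjust $f_2$ by a multiple of $g_2$ so that $|g_1f_2-g_2f_1|\ll B^{-2/3}$. This polynomial then vanishes, whence $g_1=g_2$. Similarly, if $\mathcal B_g$ meets the arc of $\Mf(B^{6/5})$ about $\u a/q$, then $|qf-ga|\ll B^{-2/15}$. This forces $g$ to divide $f$, which is false. The squares are therefore disjoint subsets of $\mathfrak n$, with total measure $\gg B^{-8/3}$.

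The matrix $\Gamma=Q_1f(T)g(T)^{-1}$ is symmetric, with odd denominators, and $\Gamma g(T)$ is integral. Hence $e(\b x^T\Gamma\b x)$ is a function on the group $\Z^k/g(T)\Z^k$, which has order $\Delta$. The squared modulus of its mean is $\Delta^{-1}$ times the number of classes $\b u$ with $\Gamma\b u\in\Z^k$. So the mean has modulus at least $\Delta^{-1/2}$.

On $\mathcal B_g$ we have $B^2|Q_1\al(T)-\Gamma|\ll c'+C_0^{-3}$, which we may take as small as we please. We apply Poisson summation on the cosets of $g(T)\Z^k$. Non-zero dual vectors have length $\gg P^{-1}$, and so contribute negligibly. It follows that
\[|S_{w_1}(\u\al)|\gg B^k\Delta^{-1/2}\gg B^{2k/3}\qquad(\u\al\in\mathcal B_g).\]
The left-hand side of (\ref{low}) is thus $\gg B^{4(k-2)/3}$. Since $4(k-2)/3\ge k$, the first part of the theorem follows.

\subsection{The case $5\le k\le7$}

Suppose that $\Vc_w(B)\ll_wB^{k-\delta}$ for every $w$, where we may assume $\delta\le1/11$. Choose a closed ball on which $F(\u Q(\b x))\ne0$, and take $\chi=1$ on its image under $\u Q$. By (\ref{low}) we have $\int_{\mathfrak n}|S_w|^2\ll_wB^{k-\delta}$ for all $w$ supported in the ball. The Banach--Steinhaus theorem then provides an integer $m$ such that
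\begin{equation}\label{BS}
\int_{\mathfrak n}|S_w(\u\al)|^2d\u\al\ll\|w\|_{C^m}^2B^{k-\delta}
\end{equation}
uniformly for these $w$.

Fix one such real weight $w_0\ne0$, and let $w_{\b y}(\b x)=w_0(\b x)e(B^\eta\b y\cdot\b x)$. Let $\psi\ge0$ be a Schwartz function of integral $1$ whose Fourier transform is supported in $|\b u|\le1$. When we expand
\begin{equation}\label{avg}
\int_{\R^k}\psi(\b y)|S_{w_{\b y}}(\u\al)|^2d\b y,
\end{equation}
only pairs of vectors with difference $|\b u|\le B^{1-\eta}$ survive. The terms with $\b u=\b0$ contribute $\gg B^k$. Those with a given $\b u\ne\b0$ are negligible unless $2Q_1\al(T)\b u$ is within $B^{-1+\eta/2}$ of $\Z^k$.

In the latter event the height $H(\al)$, formed with $B^{1-3\eta/4}$ in place of $B$, is $O(B^{-\eta/4})$. By Proposition \ref{minor} with $s=1$, this happens on a set of measure $o(1)$. Hence the integral of (\ref{avg}) over $\mathfrak n$ is $\gg B^k$. However (\ref{BS}) shows that it is $O(B^{k-\delta+2m\eta})$. For small $\eta$ we have a contradiction, and Theorem \ref{t2} is proved.

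\section{Proof of Theorem \ref{t3}}

Put $B=N^{1/2}$ and fix a small $\eta>0$. There are $O(N)$ pairs with $F(\u n)=0$, and we discard them. Let $\Sf_p(\u n)=\sum_{r\ge0}C(p^r;\u n)$ be the density of $p$-adic solutions. By (\ref{C1}) and (\ref{C2}) we may enlarge $p_0$ so that $\Sf_p(\u n)\ge1/2$ for all $p>p_0$ and all $\u n$. For $p>p_0$ we also have $\Sf_p(\u n)=1+O(p^{-3/2})$ unless $p\mid F(\u n)$. Thus (\ref{Csum}) yields
\begin{equation}\label{trunc}
\sum_{\substack{q\le L\\ p\mid q\Rightarrow p>p_0}}C(q;\u n)\gg B^{-\ep}\qquad(L\gg B^\eta,\ |\u n|\le N).
\end{equation}

\subsection{Division into boxes}

Let $v$ run over $\infty$ and the primes $p\le p_0$. For $\b x\in\Q_v^k$ let $\delta_v(\b x)$ be the distance from $\b x$ to the set consisting of $\b0$ and the eigenvectors of $T$ in $\Q_v^k$. Let $J(\b x)$ be the Jacobian matrix of $\u Q$, with rows $2Q_1\b x$ and $2Q_1T\b x$.

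We have $|\b x\wedge T\b x|_v\asymp|\b x|_v\delta_v(\b x)$. Away from the eigenlines this follows by compactness. Near an eigenline with eigenvalue $\lambda$, it follows since $T-\lambda$ is invertible on the invariant complement. Hence the singular values of $J(\b x)$, or the sizes of its elementary divisors when $v$ is finite, are
\begin{equation}\label{sv}
\asymp|\b x|_v\qquad\mbox{and}\qquad\asymp\delta_v(\b x).
\end{equation}
Moreover, since an eigenvector lies in the kernel of $Q_2-\lambda Q_1$, we have
\begin{equation}\label{near}
|Q_2(\b x)-\lambda Q_1(\b x)|_v\ll\delta_v(\b x)^2
\end{equation}
for some $\lambda\in\Q_v$ which is $0$ or an eigenvalue of $T$.

For each $\u n$ counted by $\mathcal E(N)$ choose solutions $\b x_p\in\Z_p^k$ and $\b x_\infty\in\R^k$. By \cite[Lemma 9.1]{HBP}, if there is a real solution then there is one of size $O(|\u n|^{1/2})$. So we may take $|\b x_\infty|\ll B$. Write $\delta_v=\delta_v(\b x_v)$.

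Suppose first that $\prod_v\delta_v\le B^{1/2+\eta}$. Let $\delta_v'$ be the least power of $2$ exceeding $\max(\delta_v,B^{-1})$. There are $O(B^\ep)$ choices for the $\delta'_v$, and $\prod_v\delta_v'\ll B^{1/2+\eta}$. Given $n_1$ and the values of $\lambda$, the bound (\ref{near}) confines $n_2$ to an interval of length $O(\delta_\infty'^2)$, and to one residue class to a modulus $\gg\prod_p\delta_p'^{-2}$. This case therefore contributes $O(B^{3+2\eta+\ep})$ pairs.

In the remaining case we fix the dyadic sizes of all the $\delta_v$ and $|\b x_v|_v$, which can be done in $O(B^\ep)$ ways. Put $Z=\prod_v|\b x_v|_v/\delta_v$. The possible $\b x_v$ lie in tubes about finitely many lines, or in a ball about $\b0$. They can be covered by $O(|\b x_v|_v/\delta_v)$ balls of radius $\asymp c\delta_v$, where $c$ is a small constant. We obtain $O(Z)$ products of balls, which we call boxes. By the Chinese Remainder Theorem we may take each box in the form
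\[\b x_v=m(\b z+\b y_v),\qquad|\b y_p|_p\le1,\qquad|\b y_\infty|\le P.\]
Here $m$ is composed of primes $p\le p_0$, the vector $m\b z$ is integral, and $P\asymp\prod_v\delta_v$. Thus
\begin{equation}\label{PZ}
P\gg B^{1/2+\eta},\qquad PZ\ll B.
\end{equation}
We also have $\delta_p(\b z)\asymp c^{-1}$ and $\delta_\infty(\b z)\asymp c^{-1}P$, with constants independent of $c$.

\begin{prop}\label{box}
Each box accounts for $O(B^{2\eta+\ep}P^3Z^2)$ of the pairs $\u n$ counted by $\mathcal E(N)$.
\end{prop}

The $O(Z)$ boxes then contribute $O(B^{3+2\eta+\ep})$, by (\ref{PZ}). Since $\eta$ is arbitrary, the upper bound in Theorem \ref{t3} follows.

\subsection{Proof of Proposition \ref{box}: the major arcs}

We wish to solve $\u G(\b y)=\u\nu$ with $\b y\in\Z^k$, where
\[\u G(\b y)=J(\b z)\b y+\u Q(\b y),\qquad\u\nu=m^{-2}\u n-\u Q(\b z).\]
Let $\Lambda=J(\b z)\Z^k+\Z^2$, and put $m_1=[\Lambda:\Z^2]$ and $Z_\infty=|\b z|/P$. The index $m_1$ is composed of primes $p\le p_0$, and (\ref{sv}) gives $m_1\asymp\prod_{p\le p_0}|\b z|_p$. Hence $m_1Z_\infty\asymp Z$.

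If $p\le p_0$ and $c$ is small, then (\ref{sv}) shows that $\Lambda\otimes\Z_p=J(\b z)\Z_p^k\supseteq p^{-1}\Z_p^2$. The map $\u G:\Z_p^k\to\Lambda\otimes\Z_p$ therefore reduces modulo $p$ to a linear surjection. By Hensel's lemma it carries normalized Haar measure to normalized Haar measure. We also see that $\u\nu\in\Lambda$ for each $\u n$ arising from our box.

Fix a smooth weight $w\ge0$, equal to $1$ for $|\b y|\le2$ and vanishing for $|\b y|\ge3$. In this section we write
\[S(\u\al)=\sum_{\b y\in\Z^k}w(\b y/P)e(\u\al\cdot\u G(\b y)),\qquad I(\u\beta)=\int_{\R^k}w(\b y/P)e(\u\beta\cdot\u G(\b y))\,d\b y.\]
The sum is a function on $\mathbb T=\R^2/\Lambda^*$, which is an $m_1$-fold cover of $\R^2/\Z^2$. The weighted number of solutions is $m_1^{-1}\int_{\mathbb T}S(\u\al)e(-\u\al\cdot\u\nu)d\u\al$.

By (\ref{sv}) we have $\u G(P\b y)=\Xi(O\b y+\u q(\b y))$. Here $O$ is a matrix with orthonormal rows, the quadratic forms $\u q$ have coefficients $O(c)$, and the $2\times2$ matrix $\Xi$ has singular values of order $P^2Z_\infty$ and $P^2$. Integration by parts shows that $I(\u\beta)\ll_CP^k(1+P^2|\u\beta|)^{-C}$. The implicit function theorem shows that the real density satisfies
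\begin{equation}\label{real}
\int_{\R^2}I(\u\beta)e(-\u\beta\cdot\u\nu)\,d\u\beta\gg P^{k-4}Z_\infty^{-1},
\end{equation}
since $\u\nu=\u G(\b y_\infty)$ with $|\b y_\infty|\le P$.

Let $L=PZ^{-1}B^{-\eta}$, so that $L\gg B^\eta$ by (\ref{PZ}). Let $\Mf_0\subset\mathbb T$ be the union of the disjoint arcs
\[|q\u\al-\u a|\le LB^{\eta/2}P^{-2},\qquad q\le L,\quad(a_1,a_2,q)=1.\]
On such an arc write $\u\al=\u\rho+\u\beta$ with $\u\rho=\u a/q$. The function $e(\u\rho\cdot\u G(\b y))$ has period $qm_1$, and $qm_1(P^{-1}+|\u\beta||\b z|)\ll B^{-\eta/2}$. By Poisson summation, $S(\u\al)$ therefore differs negligibly from $I(\u\beta)$ times the mean of $e(\u\rho\cdot\u G(\b y))$.

By the equidistribution found above, this mean vanishes unless the order of $\u\rho$ in $\Q^2/\Lambda^*$ is free of primes $p\le p_0$. Such $\u\rho$ correspond bijectively to the points of $\Q^2/\Z^2$ of the same order $q$. Now
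\[\u G(\b y)-\u\nu=m^{-2}\big(\u Q(m\b z+m\b y)-\u n\big),\]
and $m$ is coprime to $q$. Hence the means for order $q$, multiplied by $e(-\u\rho\cdot\u\nu)$, sum to $C(q;\u n)$. Each arc contains $|\u\beta|\le B^{\eta/2}P^{-2}$, so we may extend the integral over $\u\beta$ to $\R^2$. From (\ref{trunc}) and (\ref{real}) we conclude that
\begin{equation}\label{boxmaj}
\Big|m_1^{-1}\int_{\Mf_0}S(\u\al)e(-\u\al\cdot\u\nu)\,d\u\al\Big|\gg B^{-\ep}P^{k-4}Z^{-1}.
\end{equation}

\subsection{Proof of Proposition \ref{box}: the minor arcs}

We claim that
\begin{equation}\label{boxmin}
m_1^{-1}\int_{\mathbb T\setminus\Mf_0}|S(\u\al)|^2d\u\al\ll B^{2\eta+\ep}P^{2k-5}.
\end{equation}
If $\u n$ is not represented, the integral over $\Mf_0$ is cancelled by that over its complement. So Proposition \ref{box} follows from (\ref{boxmaj}) and (\ref{boxmin}) by Bessel's inequality.

We apply Lemma \ref{theta} and Proposition \ref{minor} with $P$ in place of $B$. The points lying over $\mf(P^{1-1/k})$ contribute
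\[\ll P^{k+\ep}\big(1+P^{(k-8)/3}\big)\ll P^{2k-5+\ep}.\]
Every other point of $\mathbb T\setminus\Mf_0$ has the form $\u\al=\u a/q+\u b+\u\beta$, where $\u a$ runs over primitive residues modulo $q$, $\u b\in\Z^2/\Lambda^*$, and
\[U\le\max(q,qP^2|\u\beta|)<2U\]
for a dyadic $U$ with $L\ll U\le P^{1-1/k}$. Here (\ref{Hmaj}) gives $|S(\u\al)|^2\ll P^{2k}U^{1-k}$.

In addition, Poisson summation modulo $q$ shows that $S(\u\al)$ is negligible unless $q\u\al J(\b z)$ is within $O(B^\eta U/P)$ of $\Z^k$. By the Chinese Remainder Theorem there is a bounded $\b y_0\in\Z^k$ such that $\u\omega=J(\b z)\b y_0$ satisfies $|\u\omega|_v\asymp|\b z|_v$ for every $v$ under consideration. We need only consider $\u\al$ for which $q\u\al\cdot\u\omega$ is within $O(B^\eta U/P)$ of an integer.

Fix $q$ and $\u a$, and let $\u b$ and $\u\beta$ be uniformly distributed, with $|\u\beta|\le2U/(qP^2)$. The order of $\u\omega$ in $\Lambda/\Z^2$ divides $m_1$ and is $\gg m_1$. Hence $q\u b\cdot\u\omega$ is uniformly distributed modulo $1$ over the multiples of $1/m_2$, for some $m_2\gg m_1/(q,m_1)$. The variable $q\u\beta\cdot\u\omega$ has density $O(1/\ell)$ on an interval of length $O(\ell)$, where $\ell=UZ_\infty/P$. Their sum therefore has density $O(1+(m_2\ell)^{-1})$ modulo $1$. It follows that the proportion of $(\u b,\u\beta)$ we need consider is
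\[\ll B^\eta\Big(\frac UP+\frac{(q,m_1)}Z\Big).\]

The contribution to (\ref{boxmin}) from a given $U$ is thus
\begin{align*}
&\ll B^\eta\sum_{q<2U}q^2\Big(\frac U{qP^2}\Big)^2P^{2k}U^{1-k}\Big(\frac UP+\frac{(q,m_1)}Z\Big)\\
&\ll B^{\eta+\ep}P^{2k-4}U^{4-k}\Big(\frac UP+\frac1Z\Big).
\end{align*}
Since $k\ge5$ and $UZ\gg LZ=PB^{-\eta}$, this is $O(B^{2\eta+\ep}P^{2k-5})$. This establishes (\ref{boxmin}), and with it the proposition.

\subsection{The lower bound}

Finally we consider the forms
\[Q_1=x_1^2+\cdots+x_{k-1}^2,\qquad Q_2=x_1^2+2x_2^2+\cdots+(k-1)x_{k-1}^2+x_k^2.\]
Here $F$ has distinct linear factors, so Condition 1 holds. The normalization of Section 2.1 is not needed in what follows.

Every $\u n$ is represented over $\Z_p$ for $p>p_0$, since $\Sf_p(\u n)>0$. The Jacobian matrix has rank $2$ at $(1,0,\ldots,0,1)$. By Hensel's lemma there is therefore a modulus $q_0$ such that every $\u n\equiv(1,2)\pmod{q_0}$ is represented over $\Z_p$ for $p\le p_0$. There is a real representation whenever $0<n_1\le n_2$.

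Let $c>0$ be small. For large $N$, our residue class contains $\gg cN^{3/2}$ pairs with $0<n_1\le cN^{1/2}$ and $N/2<n_2\le N$, the implied constant being independent of $c$. All of them are represented everywhere locally. However an integral representation requires $0\le n_2-x_k^2\le kn_1$, and only $O(c^2N^{3/2})$ of the pairs satisfy this for some integer $x_k$. Taking $c$ small enough, we find that $\mathcal E(N)\gg N^{3/2}$. This completes the proof of Theorem \ref{t3}.

\begin{thebibliography}{10}

\bibitem{ABG}
N.~Arala, C.~Bernert and J.~Glas, \emph{Level sets and zeroes of a cubic and a quadratic form}, arXiv:2612.37568 (2026).

\bibitem{GKZ}
I.~M. Gelfand, M.~M. Kapranov and A.~V. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, Boston, 1994.

\bibitem{HBP}
D.~R. Heath-Brown and L.~B. Pierce, \emph{Simultaneous integer values of pairs of quadratic forms}, J. Reine Angew. Math. \textbf{727} (2017), 85--143; arXiv:1309.6767.

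\bibitem{HL}
D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{KY}
W.~Kim and K.~Yeon, \emph{On systems of quadratic forms in many variables}, arXiv:2611.40098 (2026).

\bibitem{LRMV}
J.~Li, S.~L. Rydin Myerson and P.~Vishe, \emph{A two-dimensional delta symbol method and its application to pairs of quadratic forms}, arXiv:2411.11355 (2024).

\bibitem{Mun}
R.~Munshi, \emph{Pairs of quadrics in 11 variables}, Compositio Math. \textbf{151} (2015), 1189--1214.

\bibitem{PSW}
L.~B. Pierce, D.~Schindler and M.~M. Wood, \emph{Representations of integers by systems of three quadratic forms}, Proc. London Math. Soc. (3) \textbf{113} (2016), 289--344.

\bibitem{RM}
S.~L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. \textbf{213} (2018), 205--235.

\bibitem{Seg}
D.~Segal, \emph{Ideals of finite index in a polynomial ring}, Quart. J. Math. Oxford (2) \textbf{48} (1997), 83--92.

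\end{thebibliography}

\end{document}
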